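\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] {#1} \end{enumerate}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\bI}{{\mathbf I}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}

\def\Gal{{\rm Gal}}
\def\GL{{\rm GL}}
\def\SL{{\rm SL}}
\def\Bun{{\rm Bun}}
\def\Gr{{\rm Gr}}
\def\Sht{{\rm Sht}}
\def\Fr{{\rm Fr}}
\def\Frob{{\rm Frob}}
\def\Br{{\rm Br}}
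\def\Ad{{\rm Ad}}
\def\Aut{{\rm Aut}}
\def\End{{\rm End}}
\def\Hom{{\rm Hom}}
\def\Ext{{\rm Ext}}
\def\Lie{{\rm Lie}}
\def\Spa{{\rm Spa}}
\def\ch{{\rm ch}}
\def\der{{\rm der}}
\def\ad{{\rm ad}}
\def\ssc{{\rm sc}}
\def\cInd{\text{\rm c-Ind}}

\begin{document}

\title{Depth preservation in small residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a tamely ramified reductive group over a non-archimedean local field $F$
of arbitrary residual characteristic. We prove that an irreducible representation of
$G(F)$ has depth zero if and only if its Fargues--Scholze parameter is tamely ramified.
More generally, under a condition on the roots of unity in $F$, we show that every
representation with an essentially tame parameter has the same depth as its parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over a non-archimedean local field $F$, whose
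residue field has $q$ elements and characteristic $p$. Let
$\bW_F \supset \bI_F \supset \bP_F$ be the Weil group with its inertia and wild inertia
subgroups. Fargues and Scholze \cite{FS} have attached to every irreducible smooth
representation $\pi$ of $G(F)$ a semisimple Langlands parameter
\[
\phi_\pi : \bW_F \to G^\vee \rtimes \bW_F .
\]
Their construction works for all $G$ and all $p$, but it does not tell us how ramified
$\phi_\pi$ is. The basic measure of ramification is depth. For $\pi$ this is the number
$d(\pi)$ of Moy and Prasad \cite{MoPr1,MoPr2}. For a parameter $\phi$ it is the least
$d(\phi) \geq 0$ such that $\phi$ is trivial on all ramification groups $\bI_F^r$ with
$r > d(\phi)$. One would like to know when
\begin{equation}\label{eq:D}
d(\pi) = d(\phi_\pi) .
\end{equation}

Aubert, Baum, Plymen and Solleveld \cite{ABPS} established this equality for the inner
forms of $\GL_n$. For the inner forms of $\SL_n$ they proved it when the parameter is
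\emph{essentially tame}, which means that the image of $\bP_F$ lies in a torus of
$G^\vee$. They showed that it can fail for other parameters, and they raised the question
how generally it holds. It fails for many wildly ramified groups \cite{MiPa,AuPl}, so we
assume throughout that $G$ splits over a tamely ramified extension of $F$.

For such tori \eqref{eq:D} is due to Yu \cite[\S 7.10]{Yu}, and for classical groups with
$p$ large we refer to \cite{Oi}. Recently Cotner and Feng \cite[Theorem 10.2.1]{CoFe}
proved \eqref{eq:D} whenever $p$ does not divide the order of the absolute Weyl group $W$.
They compute the parameters of the supercuspidal representations constructed by Yu,
and under their hypothesis there are no other supercuspidals.

Much less is known when $p$ divides $|W|$. For quasi-split $G$, Dat and Lanard
\cite{DaLa} showed that representations of depth zero have tame parameters; see also
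\cite{Cot}. The converse requires a lower bound on the ramification of $\phi_\pi$. Over
function fields, such a bound was obtained in \cite{GHS} for supercuspidals which are
induced from sufficiently small open subgroups. Chen, DeBacker and Tsai \cite{CDT} have
conjectured a formula for the restriction of $\phi_\pi$ to $\bI_F^{d(\pi)}$. When $p$
divides the denominator of $d(\pi)$ the predicted restriction can be trivial, so even
their conjecture leaves room for representations of positive depth with tame parameters.
\vspace{2mm}

In this paper we prove, for all $p$ and in both characteristics, that \emph{$\pi$ has
depth zero if and only if $\phi_\pi$ is tame} (Corollary \ref{cor:zero}). This comes from
a result about essentially tame parameters. For such a parameter $\phi$, let $m(\phi)$ be
the order of the group of automorphisms of the abelian group $\phi(\bP_F)$ induced by
$\bI_F$. We show in Theorem \ref{thm:main} that \emph{\eqref{eq:D} holds whenever
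$\phi = \phi_\pi$ is essentially tame and}
\begin{equation}\label{eq:R}
p \nmid [F(\mu_l) : F] \quad \text{for every prime } l \text{ dividing } m(\phi) .
\end{equation}
The number $m(\phi)$ is prime to $p$, and it divides the product of $|W|$ and the
ramification index of a splitting field of $G$. Hence \eqref{eq:R} holds for all $\phi$
once the residue field contains a certain finite field, which depends only on $p$ and that
product. For instance, for $E_8$ it always holds if $p \geq 5$, and for $p = 2$ and $p = 3$
it suffices that the residue field contains $\F_{16}$, respectively $\F_{27}$. We expect
that \eqref{eq:R} is superfluous, but we have not been able to remove it.

For arbitrary parameters we prove, without any such condition, that every failure of
\eqref{eq:D} comes from a parameter whose restriction to inertia has no invariants in the
adjoint representation (Theorem \ref{thm:reduction}).

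No construction or classification of supercuspidal representations is used. The argument
runs as follows.
\begin{itemize}
\item We keep track of the pair formed by $d(\pi)$ and $\phi_\pi |_{\bP_F}$. It survives
reduction modulo a prime $\ell \neq p$, cyclic base change of degree $\ell$, and descent
to the centralizer of an element of order $\ell$.
\item We show that the Hecke operators on $\Bun_G$ carry a mod $\ell$ representation of
$G(F)$ to representations of the same depth on all strata (Theorem \ref{thm:Hecke}). This
is an analogue, for all tame groups, of the result of \cite{ABPS} that the
Jacquet--Langlands correspondence preserves depths.
\item Suppose that the pair does not come from a smaller group. Then its mod $\ell$
representations give a semisimple category which is stable under Hecke operators.
\item The second Chern class yields a cohomology operation whose commutator with a Hecke
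operator is a Casimir element. On our semisimple category this operation vanishes. Using
two different primes $\ell$, we deduce that inertia has no invariants in the adjoint
representation. For a tame parameter that is only possible if the group is a torus.
\end{itemize}

The first step rests on the modular functoriality of Treumann--Venkatesh \cite{TrVe} and
Feng \cite{Fen}. The idea to combine it with base change and with congruences at several
primes is taken from \cite{DaLa,Cot,CoFe}. The second step is a geometric version of the
intertwining argument of Moy and Prasad, in the spirit of \cite{Yan}. The last step was
suggested by the derived Satake equivalence \cite{BeFi} and by ideas of Beraldo \cite{Ber}
in the geometric Langlands program. Over global function fields, characteristic classes
and Hecke operators are combined in \cite{WaWe}, following work of Feng, Yun and Zhang.

\section{The local Langlands correspondence of Fargues and Scholze}

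\subsection{The statement of the correspondence} \

Let $\varpi$ be a uniformizer of $F$ and let $\mf o_F \supset \mf p_F$ be as usual. The
letter $\ell$ denotes a prime different from $p$, and $k = \overline\F_\ell$. Our
representations are smooth, with coefficients in $\C$, $\overline\Q_\ell$ or $k$. We call
$\ell$ \emph{large} if it exceeds a constant which depends only on the absolute root datum
of $G$ and on the degree of a splitting field. The same constant then works over every
finite extension of $F$.

Let $\Bun_G$ be the stack of $G$-bundles on the Fargues--Fontaine curve. Its strata
$i_b : \Bun_G^b \to \Bun_G$ are indexed by the Kottwitz set $B(G)$, and sheaves on
$\Bun_G^b$ are representations of a group $G_b (F)$. The group $G_b$ is tamely ramified
and $G_b^\vee$ is a Levi subgroup of $G^\vee$, which is proper unless $b$ is basic. The
stratum $b = 1$ is open and $G_1 = G$. Every representation $V$ of $G^\vee$ defines a Hecke
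operator $T_V$ on the derived category of sheaves on $\Bun_G$. It preserves colimits and
compact objects, and $T_{V^*}$ is its left and right adjoint \cite[\S IX.2]{FS}.

\begin{thm}\label{thm:FS} \cite[Theorem I.9.6 and \S IX.5--IX.7]{FS},
\cite[Theorem 1.1]{Sch}
\enuma{
\item The map $\pi \mapsto \phi_\pi$ comes from a homomorphism from the excursion algebra
to the Bernstein centre, which is defined over $\Z_\ell [\sqrt q]$.
\item For complex $\pi$, the parameter does not depend on $\ell$ or on the isomorphism
$\C \cong \overline\Q_\ell$ (compatible with $\sqrt q$).
\item The map is compatible with class field theory for tori, with twists by characters,
with Weil restriction, with parabolic induction, and with pullback along homomorphisms that
induce an isomorphism of adjoint groups.
\item If $\pi'$ is an irreducible subquotient of a cohomology group of
$i_b^* T_V i_{1!} \pi$, then $\phi_{\pi'} |_{\bP_F}$ and $\phi_\pi |_{\bP_F}$ are conjugate
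in $G^\vee$.
}
\end{thm}

\subsection{The depth of representations} \

Let $\mc B (G,F)$ be the Bruhat--Tits building and $\mf g = \Lie (G)$. Fix a character of
$F / \mf p_F$ which is nontrivial on $\mf o_F$. Let $x \in \mc B(G,F)$ and $r > 0$. Via the
Moy--Prasad isomorphism \cite[Theorem 13.5.1]{KaPr}, every $X \in \mf g^*_{x,-r}$ defines a
character $\chi_X$ of $G(F)_{x,r} / G(F)_{x,r+}$. The following are equivalent, over any
complete discretely valued field with perfect residue field \cite{MoPr1,AdDe}:
\begin{itemize}
\item the image of $X$ in $\mf g^*_{x,-r} / \mf g^*_{x,(-r)+}$ is unstable for the
reductive quotient at $x$;
\item $X \in \mf g^*_{y,(-r)+}$ for some point $y$ of the building.
\end{itemize}
If they fail, we say that $X$ and $\chi_X$ are \emph{nondegenerate of depth $r$}. Notice
that the second condition holds if $X$ vanishes on the Lie algebra of a rational Borel
subgroup.

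\begin{thm}\label{thm:MP} \cite{MoPr1,MoPr2}, \cite[\S II.5]{Vig}, \cite[Appendix]{Dat} \\
An irreducible representation has depth $r > 0$ if and only if it contains a nondegenerate
character of depth $r$. Parabolic induction preserves depths. For $r \geq 0$ there is an
idempotent $e_r$ in the Bernstein centre over $\Z [1/p]$ which acts by $1$ on the
irreducible representations of depth $r$ and by $0$ on the others.
\end{thm}

We say that a representation has \emph{pure depth} $r$ if $e_r$ acts on it by $1$.

\begin{lem}\label{lem:nondeg}
A nondegenerate $X$ remains so over every tamely ramified extension of $F$.
\end{lem}
\begin{proof}
We may assume that the extension is finite and Galois. If $X$ becomes degenerate, then for
some $s > -r$ the set of points $y$ of the larger building with $X \in \mf g^*_{y,s}$ is
nonempty. It is closed, convex and Galois-stable, so it contains a Galois-fixed point. By
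tame descent that point lies in $\mc B (G,F)$, so $X$ is degenerate over $F$.
\end{proof}

\subsection{Wild inertia and congruences} \

The restriction of a parameter to $\bP_F$ is a homomorphism to $G^\vee$ whose image is a
finite $p$-group. The conjugacy classes of such homomorphisms are the same over
$\overline\Q$, $\C$, $\overline\Q_\ell$ and $k$, and they divide the space of parameters
over $\overline\Z_\ell$ into open and closed pieces \cite{DHKM}. By a \emph{wild type} for
$G$ we mean a $\Gal (\overline\Q / \Q)$-orbit of such classes. The depth of a parameter,
its essential tameness and the number $m(\phi)$ depend only on its wild type.

By Theorem \ref{thm:FS}.a, a wild type $\psi$ gives an idempotent $e_\psi$ in the Bernstein
centre over $\Z_\ell [\sqrt q]$. It acts by $1$ precisely on the irreducible representations
whose parameter has wild type $\psi$. We put
\[
\mc D (G) = \{ (d(\pi), \text{wild type of } \phi_\pi) : \pi \text{ irreducible} \} .
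\]

\begin{lem}\label{lem:coeff}
The set $\mc D (G)$ is the same for the coefficient fields $\C$, $\overline\Q_\ell$ and
$\overline\F_\ell$, for all $\ell \neq p$.
\end{lem}
\begin{proof}
A pair $(r,\psi)$ occurs over a field $\Lambda$ if and only if
$e_r e_\psi C_c (G(F)/K, \Lambda) \neq 0$ for some open pro-$p$ subgroup $K$. Over the local
ring $\Z_\ell [\sqrt q]$ this module is projective, hence free. So $\overline\Q_\ell$ and
$\overline\F_\ell$ give the same set. Now use Theorem \ref{thm:FS}.b.
\end{proof}

We consider two kinds of automorphisms $\sigma$ of order $\ell$, with $H = G^\sigma$.
\begin{enumerate}[(I)]
\item $G = \mathrm{Res}_{E/F} H_E$, where $E/F$ is cyclic of degree $\ell$ and $\sigma$
generates $\Gal (E/F)$.
\item $\ell$ is large and $\sigma$ is conjugation by a noncentral element of $G(F)$ of
order $\ell$. Then $H$ is connected, and it becomes a proper Levi subgroup of $G$ over an
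unramified extension. Thus $H^\vee$ is a Levi subgroup of $G^\vee$.
\end{enumerate}
Normalize $k$-valued Haar measures so that $K$ and $K^\sigma$ have the same volume for all
$\sigma$-stable open pro-$p$ subgroups $K \subset G(F)$. Restriction of functions is then a
homomorphism $C_c^\infty (G(F),k)^\sigma \to C_c^\infty (H(F),k)$ of convolution algebras
\cite{TrVe}. It induces the Brauer homomorphism $\Br$ from the $\sigma$-invariants in the
Bernstein centre of $G(F)$ to the Bernstein centre of $H(F)$, characterized by
\begin{equation}\label{eq:Br}
\Br (z) * (f |_{H(F)}) = (z * f) |_{H(F)} \qquad \text{for $\sigma$-invariant } f .
\end{equation}

Feng \cite[\S 9]{Fen} proved, for all $\ell \neq p$, that the linearization of
$z \mapsto \Br \big( \prod_i \sigma^i z \big)$ corresponds on excursion algebras to pullback
along an L-homomorphism ${}^L H \to {}^L G$. Up to a Frobenius twist, the restriction of
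that L-homomorphism to $H^\vee \times \bP_F$ is given by the diagonal embedding in case (I)
and by the Levi embedding in case (II), see \cite[\S 7]{Fen} and \cite[\S 4]{CoFe}. As wild
types are insensitive to Frobenius twists, we have:

\begin{thm}\label{thm:Feng} \textup{(Feng)}
In both cases $\Br \big( \prod_i \sigma^i e_\psi \big) = \sum_{\psi'} e^H_{\psi'}$, where
$\psi'$ runs over the wild types for $H$ that map to $\psi$.
\end{thm}

We need the counterpart for depth.

\begin{prop}\label{prop:Br}
In both cases $\Br (e_r) = e_r^H$ for all $r \geq 0$.
\end{prop}
\begin{proof}
Let $\pi$ be an irreducible $k$-representation of $H(F)$ of depth $r > 0$. It contains a
nondegenerate character $\chi_X$ of some $H(F)_{x,r} = G(F)_{x,r}^\sigma$. Regard $X$ as a
$\sigma$-invariant element of $\mf g^*_{x,-r}$. Every $\sigma$-fixed point of $\mc B (G,F)$
comes from the extended building of $H$ \cite{PrYu}. So the proof of Lemma \ref{lem:nondeg}
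shows that $X$ is nondegenerate for $G$.

Let $f$ be the idempotent attached to the character $\chi_X$ of $G(F)_{x,r}$. It is
$\sigma$-invariant, and $e_r * f = f$ by Theorem \ref{thm:MP}. Its restriction to $H(F)$ is
the idempotent attached to the original character. By \eqref{eq:Br}, $\Br (e_r)$ acts on
$\pi$ by $1$. For $r = 0$ we argue in the same way with the trivial character of
$G(F)_{x,0+}$. The idempotents $\Br (e_r)$ are mutually orthogonal, so $\Br (e_r)$ and
$e_r^H$ agree on all irreducible representations. Hence they are equal.
\end{proof}

\begin{cor}\label{cor:Br} \
\enuma{
\item Let $E/F$ be a tower of cyclic extensions of prime degrees different from $p$. If
$(r,\psi) \in \mc D (G)$, then $(e(E/F) r, \psi) \in \mc D (G_E)$.
\item In case \textup{(II)}, $\Br (e_r e_\psi) = 0$ unless $(r,\psi)$ is the image of an
element of $\mc D (H)$.
}
\end{cor}
\begin{proof}
We have $\Br \big( \prod_i \sigma^i (e_r e_\psi) \big) = \sum_{\psi'} e_r^H e^H_{\psi'}$.
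This gives (b), because inner automorphisms act trivially on the Bernstein centre. In case
(I) it shows that $\mc D (H)$ maps into $\mc D (\mathrm{Res}_{E/F} H_E)$. By Lemma
\ref{lem:coeff} we may change $\ell$ at every step of the tower, and (a) follows. The
ramification index $e(E/F)$ appears when we renormalize the valuation.
\end{proof}

\section{Hecke operators and depth}\label{sec:Hecke}

In this section $\ell \neq p$ is arbitrary and all sheaves have coefficients in $k$.

\subsection{Moy--Prasad groups on the Fargues--Fontaine curve} \

Fix a complete algebraically closed field $C \supset \overline\F_q$ and a homomorphism
$\R \to C^\times$, $a \mapsto \omega^a$, with $|\omega^a| = q^{-a}$. We work with v-stacks
over $C$. This does not affect the category of sheaves on $\Bun_G$
\cite[Corollary V.2.3]{FS}. For an affinoid perfectoid space $S = \Spa (R,R^+)$ over $C$,
with spectral norm $|\cdot|$, the ring $W_{\mf o_F}(R^+)[1/\varpi [\omega]]$ carries the norms
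\[
\Big| \sum\nolimits_n [c_n] \varpi^n \Big|_a = \sup\nolimits_n |c_n|^a q^{-n} .
\]
Let $\B (S)$ be its completion for $|\cdot|_1$ and let $\A (S)$ be its completion for
$\max (|\cdot|_1, |\cdot|_q)$. These are the rings of functions on a circle and on an
annulus. They are algebras over $\breve F$, the completed maximal unramified extension of
$F$, and they define v-sheaves $\B$ and $\A$. A superscript $\circ\circ$ indicates the
elements of norm $< 1$.

Restriction and Frobenius give two maps $\A \to \B$, neither of which increases norms. The
curve $X_S$ is obtained from the annulus by identifying its boundary circles via $\Fr$.
Therefore every $\beta \in G(\B (S))$ defines a $G$-bundle $\mc E_\beta$ on $X_S$. An
isomorphism $\mc E_\beta \to \mc E_{\beta'}$ is an element $u \in G(\A (S))$ with
$u \beta = \beta' \Fr (u)$.

Let $\D$ be the perfectoid closed unit disc, with coordinate $\lambda$, and put
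$\D_S = \D \times S$. We will use repeatedly that pullback along $\D \times Z \to Z$ does not
change the cohomology of \'etale sheaves, for any small v-stack $Z$.

\begin{lem}\label{lem:AS} \
\enuma{
\item If $S$ is strictly totally disconnected, then every $f \in \B (S)$ equals
$u - \Fr (u)$ for some $u \in \A (S)$ with $|u| \leq |f|$. Hence
$1 - \Fr : \A / \A^{\circ\circ} \to \B / \B^{\circ\circ}$ is surjective with kernel
$F / \mf p_F$, and our additive character defines a multiplicative local system $\mc L$ on
$\B / \B^{\circ\circ}$.
\item Let $\beta = \sum_n [c_n] \varpi^n \in \B (S)$ be a finite sum such that
\begin{equation}\label{eq:beta}
|\beta| < q, \qquad c_0 \in R^\times, \qquad |c_0^{-1}| < 1 .
\end{equation}
Let $\mc L_\beta$ be the pullback of $\mc L$ along $[\lambda] \beta : \D_S \to \B$. Then
$R\Gamma (\D \times Z, \mc L_\beta \otimes \mc F) = 0$ for every small v-stack $Z$ over $S$
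and every bounded \'etale complex $\mc F$ on $Z$. The same holds for $\mc L_\beta^{-1}$.
}
\end{lem}
\begin{proof}
(a) Consider first $f = [c] \varpi^n$. If $|c| < 1$, take
$u = \sum_{i \geq 0} [c^{q^i}] \varpi^n$. If $|c| \geq 1$, choose $w \in R$ with
$w - w^q = c$ and put $u = [w] \varpi^n$. Then $|w|^q \leq |c|$, so $|u| \leq |f|$. From
\begin{equation}\label{eq:Teich}
\big| [v + w] - [v] - [w] \big|_a \leq q^{-1} \max (|v|,|w|)^a
\end{equation}
we get $|f - u + \Fr (u)| \leq q^{-1} |f|$. Finite sums $\sum_n [c_n] \varpi^n$ are dense,
so successive approximation proves the first claim. The second follows because the kernel of
$1 - \Fr$ on $\A$ is $\underline F$.

(b) We treat the terms $[\lambda c_n] \varpi^n$ separately. For $n < 0$ we have $|c_n| < 1$,
and the above series trivializes the torsor. For $n \geq 0$ we pass to the cover
$w - w^q = \lambda c_n$. As $|c_n| < q^{n+1}$, \eqref{eq:Teich} shows that $[w] \varpi^n$ is
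a solution modulo $\B^{\circ\circ}$, and that replacing $w$ by $w + v$ with $v \in \F_q$ adds
$[v] \varpi^n$ to it modulo $\A^{\circ\circ}$. So the terms with $n > 0$ contribute nothing
either, and $\mc L_\beta$ is attached to a nontrivial character of the Galois group $\F_q$ of
the cover $w - w^q = c_0 \lambda$. This cover is the disc $|w|^q \leq |c_0|$, which is
isomorphic to $\D_S$. Hence $\mc F$ has the same cohomology on $\D \times Z$ and on its
cover, and the nontrivial isotypic components vanish.
\end{proof}

Let $b \in G(\breve F)$ and let $M \subset G_{\breve F}$ be the centralizer of its Newton
cocharacter. Let $MU$ be the parabolic subgroup such that $\Lie (U)$ accounts for the
positive slopes of the adjoint bundle of $\mc E_b$. The map $\Fr_b = \Ad (b) \circ \Fr$
stabilizes $M$ and $U$, and it defines the $F$-form $G_b$ of $M$. We have
$\Aut (\mc E_b) = G_b (F) \ltimes \widetilde U$, where $\widetilde U = U(\A)^{\Fr_b}$ is an
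iterated extension of positive Banach--Colmez spaces \cite[Proposition III.5.1]{FS}.

Fix a tame extension $F' = \breve F (\varpi^{1/e})$ which splits $G$, and put
$\Gamma = \Gal (F' / \breve F)$. A point $x \in \mc B (G_b,F)$ determines a norm $|\cdot|_x$
on $\Lie (M)$, whose closed ball of radius $q^{-s}$ is the Moy--Prasad lattice of index $s$.
It has an orthogonal basis in $\Lie (G_b)$. Over $F'$ choose a split maximal torus of $M$
with $x$ in its apartment. For $s \geq 0$, the product of the open discs of radius $q^{-s}$
in this torus and in its root subgroups is an analytic subgroup $M_{x,>s}$. Over a field with
value group $\R$ the point $x$ becomes hyperspecial, and $M_{x,>s}$ becomes a principal
congruence subgroup of the corresponding reductive model. Thus $M_{x,>s}$ depends only on
$x$ and $s$, and it is cut out by finitely many strict inequalities on regular functions. It
descends to $\breve F$ and is stable under $\Fr_b$.

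The product coordinates give an isomorphism from $M_{x,>0}$ to the open unit ball of
$\Lie (M)$, with derivative the identity. By the Schwarz lemma, two such isomorphisms differ
at a point of norm $\delta$ by at most $\delta^2$. Averaging over $\Gamma$ therefore yields
one that is defined over $\breve F$. We call it $\log$. Again by the Schwarz lemma,
\begin{equation}\label{eq:log}
\begin{aligned}
|\log (m m') - \log m - \log m'|_x & \leq |\log m|_x \, |\log m'|_x , \\
|\log \Fr_b (m) - \Fr_b (\log m)|_x & \leq |\log m|_x^2 .
\end{aligned}
\end{equation}
For $s > 0$ we put
\[
\mc P = M_{x,>s} \ltimes U, \qquad K = G_b (F)_{x,s+}, \qquad
\widetilde K = K \ltimes \widetilde U .
\]

\begin{lem}\label{lem:Lang}
The Lang map $\mc P (\A) \to \mc P (\B)$, $u \mapsto u \, \Fr_b (u)^{-1}$, is a
$\widetilde K$-torsor. Pullback along a $\mc P (\A)$-torsor does not change the cohomology
of bounded \'etale complexes.
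\end{lem}
\begin{proof}
The group of $\Fr_b$-fixed points in $\mc P (\A)$ is $\widetilde K$, so for the first claim
we only need surjectivity. Let $m \in M_{x,>s}(\B (S))$, with $S$ strictly totally
disconnected. By Lemma \ref{lem:AS}.a and \eqref{eq:log} there is $u$ with
$|\log u|_x \leq |\log m|_x$ and $|\log (u^{-1} m \Fr_b (u))|_x \leq |\log m|_x^2$.
Iteration shows that $m$ lies in the image. This reduces us to elements of $U(\B)$. The
group $U$ has an $\Fr_b$-stable filtration by vector groups whose bundles have positive
slopes. The $H^1$ of such a bundle, which is the cokernel of $1 - \Fr_b$, vanishes v-locally
\cite[Proposition II.2.5]{FS}.

As a v-sheaf, $\mc P (\A)$ is the product of a ball in $\A^{\dim M}$ with $\A^{\dim U}$.
Multiplication by $[\lambda]$ is a homotopy, parametrized by $\D$, from its identity map to
a constant map. This proves the second claim for trivial torsors. The general case follows by
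descent.
\end{proof}

Suppose now that $s < \rho < 2s$ and $K = G_b (F)_{x,\rho}$, and let
$X \in \Lie (G_b)^*_{x,-\rho}$. By \eqref{eq:log}
\[
\kappa : \mc P (\B) \to \B / \B^{\circ\circ}, \qquad \kappa (m u) = X (\log m)
\]
is a homomorphism. So is its version for $\A$, and together they intertwine the Lang map with
$1 - \Fr$. On $K$ the map $\kappa$ induces $\chi_X$. Consequently
\begin{equation}\label{eq:kappa}
\text{the pushout of the Lang torsor along } \chi_X \text{ is } \kappa^* \mc L .
\end{equation}

\subsection{Discs in the intersection of two Moy--Prasad groups} \label{par:discs} \

We take two sets of data $(b_i,x_i,s_i)$ as above, with $b_1 = 1$ and $b_2 = b$. They give
groups $\mc P_1 = G_{x_1,>s_1}$ and $\mc P_2 = M_{x_2,>s_2} \ltimes U$. We assume that for one
index $j \in \{1,2\}$ we have $s_j > s_{3-j}$, and that $\kappa$ is defined on $\mc P_j$ by a
\emph{nondegenerate} $X$ of depth $\rho \in (s_j, 2 s_j)$.

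\begin{prop}\label{prop:disc}
Let $S$ be strictly totally disconnected and let $g \in G(\B (S))$. Locally on $S$ there exist
$h_i \in \mc P_i (\B (\D_S))$ such that $h_2 = g h_1 g^{-1}$ and
$\kappa (h_j) = [\lambda] \beta$, with $\beta$ as in \eqref{eq:beta}.
\end{prop}
\begin{proof}
In the first three steps we assume that $S = \Spa (C',C'^+)$ with $C'$ an algebraically closed
field. Write $\B' = \B \otimes_{\breve F} F'$. The norms on $\B' (S)$ and $\B' (\D_S)$ are
multiplicative. Let $L$ be the fraction field of $\B' (S)$. Its value group is $\R$. By
\eqref{eq:Teich} its residue field is $\mf f (t^{1/e})$, where $\mf f$ is the residue field of
$C'$ and $t^{1/e}$ is the class of $\varpi^{1/e} / [\omega^{1/e}]$.

\textbf{Step 1:} the restriction of $X$ to the Lie algebra of any Borel subgroup of
$(G_{b_j})_L$ still has norm $q^\rho$.

Write $X$ in the dual of a Chevalley basis over $F'$ adapted to $x_j$. Modulo elements of
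smaller norm, its coordinates are of the form $[a_\nu] \varpi^{n_\nu}$ with
$a_\nu \in \overline\F_q$, and the $a_\nu$ are the coordinates of the image $\overline X$ of $X$
in the graded quotient. We move $x_j$ to the origin by a torus element with entries
$[\omega^a]$, and we multiply $X$ by $[\omega^\rho]$. The result has norm $1$, and its reduction
$\widetilde X$ has coordinates $a_\nu t^{n_\nu}$.

Suppose that the claim fails. Then $\widetilde X$ vanishes on the Lie algebra of a Borel subgroup
defined over $\mf f (t^{1/e})$. Now regard $\widetilde X$ as a functional for the split group
over $\mf f ((t^{1/e}))$. There it lies in the lattice of index $-\rho$ at $x_j$, its image in the
graded quotient is again $\overline X$, and it is degenerate. Hence $\overline X$ is unstable
over $\mf f$, so also over $\overline\F_q$. This contradicts Lemma \ref{lem:nondeg}.

\textbf{Step 2:} a disc over $F'$.

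We use the Iwasawa decomposition of $G(L)$ and the Cartan decomposition of $M(L)$. They provide
$u \in U(L)$ and a split maximal torus $T \subset M_L$ whose apartment contains both $x_2$ and
$y = u^{-1} g x_1$. For a root $\alpha$ of $M$, compare the discs of radius $q^{-s_j}$ in the root
subgroup $U_\alpha$ with respect to $x_2$ and to $y$. Which of the two contains the other is
determined by the sign of $\alpha (y - x_2)$.

If $j = 2$, let $B \supset T$ be a Borel subgroup of $M_L$ such that for all its roots the disc
for $x_2$ lies in the disc for $y$. If $j = 1$, take the opposite Borel subgroup and let $B$ be
its product with $U$; in this case we also transport $x_1$ and $X$ by $u^{-1} g$. As
$s_j > s_{3-j}$, in both cases the discs of radius $q^{-s_j}$ in $T$ and in the root subgroups of
$B$, measured at $x_j$, lie in $\mc P_2 \cap G_{y,>s_1}$.

By Step 1, $X$ attains its norm on a vector $Y \in \Lie (B)$ of norm $1$ which is either a root
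vector or the derivative of a cocharacter $\nu$ of $T$. Let $\eta (a)$ be the element of the root
subgroup corresponding to $aY$, respectively $\eta (a) = \nu (1 + a)$. Put
$\eta_2 = u \eta u^{-1}$ and $\eta_1 = g^{-1} \eta_2 g$. Conjugation by $u$ preserves $\mc P_2$
and the projection to $M$. So for $a$ in any valued extension of $L$ with $|a| < q^{-s_j}$, we have
$\eta_i (a) \in \mc P_i$. Moreover $\kappa (\eta_j (a)) = a X(Y)$ modulo elements of norm $< 1$,
by the Schwarz lemma and because $\rho < 2 s_j$.

The matrix entries of $\eta_i (a)$ are polynomials in $a$ or Laurent polynomials in $1 + a$, with
coefficients in $L$, and $\eta_i (0) = 1$. Let $a_0 \in \B' (S)$ be a common denominator of these
coefficients and of $X(Y)$. Since $|X(Y)| = q^\rho > q^{s_j}$, we can rescale $a_0$ by some
$[\omega^a]$ so that $|a_0| < q^{-s_j}$ and $\beta_0 = a_0 X(Y)$ satisfies $1 < |\beta_0| < q$.
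Consider the group
\[
\mc H = \{ (h_1,h_2) \in \mc P_1 (\B' (\D_S)) \times \mc P_2 (\B' (\D_S)) : h_2 = g h_1 g^{-1} \} .
\]
For $a_1 \in \B' (S)$ of norm $1$, the elements $\eta_i ([\lambda] a_0 a_1)$ form a point of $\mc H$
at which $\kappa$ takes the value $[\lambda] \beta_0 a_1$.

\textbf{Step 3:} descent.

Choose a monomial $a_1 = [\omega^{-n/e}] \varpi^{n/e}$ such that the norm of $\beta_0 a_1$ is
attained by its $\varpi^0$-term. As $p \nmid e$, the trace $\beta \in \B (S)$ of $\beta_0 a_1$ has
the same norm and the same property. After truncating it modulo $\B^{\circ\circ}$, it satisfies
\eqref{eq:beta}. The element $[\lambda] \beta$ is $\Gamma$-invariant and lies in $\kappa (\mc H)$.

The kernel of $\kappa$ on $\mc H$ is a closed subgroup of $\mc P_1 (\B' (\D_S))$. It is complete for
the filtration by the groups $G_{x_1, > n s_1}$, whose successive quotients are abelian and killed by
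a power of $p$. So its first $\Gamma$-cohomology is trivial, and
$[\lambda] \beta \in \kappa (\mc H^\Gamma)$. This is what we needed.

\textbf{Step 4:} general $S$.

Apply the above to a connected component $S_0$ of $S$. The ring $\B (\D_{S_0})$ is the completed
direct limit of the rings $\B (\D_{S'})$, where $S'$ runs over the open and closed neighbourhoods of
$S_0$, and its norm is the infimum of their norms. We approximate the coordinates of $h_2$ and the
coefficients of $\beta$ over some $S'$. The conditions $h_2 \in \mc P_2$, $g^{-1} h_2 g \in \mc P_1$,
$\kappa (h_j) = [\lambda] \beta$ and \eqref{eq:beta} amount to finitely many strict inequalities. They
hold on $S_0$ if the approximation is close enough, and hence on a sufficiently small $S'$.
\end{proof}

\subsection{Depth preservation for Hecke operators} \

\begin{thm}\label{thm:Hecke}
Let $\pi$ be a $k$-representation of $G(F)$ of pure depth $r$. For every representation $V$ of
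$G^\vee$ and every $b \in B(G)$, the cohomology groups of $i_b^* T_V i_{1!} \pi$ are representations
of $G_b (F)$ of pure depth $r$.
\end{thm}
\begin{proof}
Let $r' \neq r$. We must show that $e_{r'}$ annihilates this complex. Put $\rho = \max (r,r')$ and
$\rho' = \min (r,r')$. Take $j = 1$ if $r > r'$ and $j = 2$ otherwise. With $b_1 = 1$ and $b_2 = b$,
consider pairs
\[
(K_j,\chi_j) = (G_{b_j}(F)_{x_j,\rho}, \chi_X), \qquad
(K_{3-j},\chi_{3-j}) = (G_{b_{3-j}}(F)_{x_{3-j},\rho'+}, 1) ,
\]
where $X$ is nondegenerate. By Theorem \ref{thm:MP}, $\pi$ has a resolution by direct sums of
representations $e_r \, \cInd_{K_1}^{G(F)} \chi_1$, and every nonzero representation of $G_b (F)$ of
pure depth $r'$ contains some $\chi_2$. So it suffices to prove that
\begin{equation}\label{eq:RHom}
R\Hom_{K_2} \big( i_b^* T_V i_{1!} \cInd_{K_1}^{G(F)} \chi_1 , \chi_2 \big) = 0 .
\end{equation}
We choose $s_j$ slightly smaller than $\rho$ and $s_{3-j}$ slightly larger than $\rho'$. Then
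$K_i = G_{b_i}(F)_{x_i,s_i+}$, and we are in the situation of Paragraph \ref{par:discs}.

We put the leg of the Hecke operator at a classical point $z$ in the interior of the annulus, with
equation $\xi \in \A (C)$. Let $\Sht$ be the space of modifications
$\mc E_{b_1} \dashrightarrow \mc E_{b_2}$ at $z$ which lie in the support of the Satake sheaf of $V$.
Since $\Sht / K_1$ is \'etale over a finite union of Schubert varieties, Verdier duality identifies the
left hand side of \eqref{eq:RHom} with
\[
R\Gamma \big( [\Sht / K_1 \times K_2], \mc F \big), \qquad
\mc F = \mc S \otimes \chi_1^{-1} \otimes \chi_2 .
\]
Here $\mc S$ is the dual of the Satake sheaf, pulled back from the local Hecke stack. We may replace
$K_i$ by $\widetilde K_i$, because positive Banach--Colmez spaces are acyclic
\cite[Proposition V.2.1]{FS}.

Let $\mc Y$ be the v-sheaf of those $g \in G(\A [1/\xi])$ whose relative position at $z$ is bounded as
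above, and put
\[
\mc Z = \{ (k_1,k_2,g) \in \mc P_1 (\B) \times \mc P_2 (\B) \times \mc Y :
g k_1 b_1 = k_2 b_2 \Fr (g) \} .
\]
Thus $g$ is a modification $\mc E_{k_1 b_1} \dashrightarrow \mc E_{k_2 b_2}$. A preimage of $k_i$ under
the Lang map is an isomorphism $\mc E_{b_i} \to \mc E_{k_i b_i}$. So by Lemma \ref{lem:Lang}, $\mc Z$ is
a $\mc P_1 (\A) \times \mc P_2 (\A)$-torsor over $[\Sht / \widetilde K_1 \times \widetilde K_2]$, and it
remains to see that $R\Gamma (\mc Z, \mc F) = 0$. By \eqref{eq:kappa}, on $\mc Z$ the complex $\mc F$ is
the tensor product of a complex pulled back from $\mc Y$ with the pullback of $\mc L^{\pm 1}$ along
$\kappa (k_j)$.

We claim that the direct image of $\mc F$ on the v-site of $\mc Y$ vanishes. By Proposition
\ref{prop:disc}, it is enough to show that $R\Gamma (\mc Z_S, \mc F) = 0$ for every $S \to \mc Y$ over
which $h_1, h_2$ and $\beta$ exist. The map
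\[
(\lambda,k_1,k_2) \mapsto (\lambda, h_1 (\lambda) k_1, h_2 (\lambda) k_2)
\]
is an automorphism of $\D \times \mc Z_S$. As $\kappa$ is a homomorphism and $\mc L$ is multiplicative, it
pulls $\mc F$ back to $\mc L_\beta^{\pm 1} \otimes \mc F$. Hence
\[
R\Gamma (\mc Z_S, \mc F) \cong R\Gamma (\D \times \mc Z_S, \mc F) \cong
R\Gamma (\D \times \mc Z_S, \mc L_\beta^{\pm 1} \otimes \mc F) ,
\]
which is zero by Lemma \ref{lem:AS}.b.
\end{proof}

\section{Hecke operators and characteristic classes}\label{sec:Chern}

In this section $G$ is semisimple and simply connected, $\ell$ is large, and the coefficient field is
$k$. The group $G^\vee$ is adjoint. We write $\mf s$ for its Lie algebra, regarded as a representation
of ${}^L G$.

\subsection{The second Chern class} \

We continue to work over $C$. The diamond $D = \mathrm{Div}^1_C$ of degree one divisors on the curve is
proper and cohomologically smooth \cite[Proposition II.1.21]{FS}. A finite dimensional representation $N$
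of $\bW_F$ gives a local system on $D$, and $R\Gamma (D,N) = R\Gamma (\bW_F,N)$ \cite[\S IV.7]{FS}. The
dualizing complex is $k(1)[2]$, where $k(1)$ is the cyclotomic character.

Fix a point $i : z \to D$ and an isomorphism $i^! k \cong k[-2]$. This gives a Gysin map $i_* k \to k[2]$.
For complexes $\mc N, \mc N'$ on a stack over $D$ and $\Omega : i^* \mc N \to i^* \mc N'$, we let $[\Omega]$
be the composite
\[
\mc N \to i_* i^* \mc N \xrightarrow{\;\Omega\;} i_* i^* \mc N' \to \mc N' [2] .
\]
Let $T_z$ be the Hecke operator $T_{\mf s}$ with its leg fixed at $z$. Let $T_y$ be the same operator with a
variable leg $y \in D$; it takes values in sheaves on $\Bun_G \times D$. Fusion provides an isomorphism
$T_z T_y \cong T_y T_z$, and the fibre of this functor at $y = z$ is $T_{\mf s \otimes \mf s}$.

Given a vector bundle on $X_S$, we can restrict it to a variable divisor $x \in D$. By means of the Kummer
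sequence and the projective bundle formula, this restriction has Chern classes in
$H^{2n}(S \times D, k(n))$. For a $G$-bundle $\mc E$ we write $\ch_2 (\mc E)$ for the second Chern character
of the adjoint bundle, obtained in this way.

Let $\Gr$ be the support of the Satake sheaf of $\mf s$ in the affine Grassmannian at $z$. Over
$\Gr \times D$, the universal modification of the trivial bundle is trivialized on the locus $x \neq z$. The
universal class $\ch_2$ lifts uniquely to the cohomology of $B\GL_n$ relative to its base point. So,
trivializing the Tate twist at $z$, we obtain a class
\[
c \in H^4_{\Gr \times z}(\Gr \times D, k(2)) \cong H^2 (\Gr,k) .
\]
The space $\Gr$ is connected, and $H^1 (\Gr,k) = 0$ because the Schubert cells have no odd cohomology.
Moreover the positive loop group $L^+ G$ is connected. Hence the Leray spectral sequence shows, for the
$\Gr$-bundle $\Gr_Z \to Z$ attached to any $L^+ G$-torsor on a v-stack $Z$:
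\begin{equation}\label{eq:H2}
\{ \text{classes in } H^2 (\Gr_Z,k) \text{ vanishing on the unit section} \} = H^0 (Z, H^2 (\Gr,k)) .
\end{equation}
In particular $c$ extends canonically to the local Hecke stack $[L^+ G \backslash \Gr]$. Cup product with it
defines a natural transformation $c : T_z \to T_z [2]$.

\begin{lem}\label{lem:theta}
Suppose that $q \equiv 1 \bmod \ell$, and trivialize $k(1)$ on $D$. Put
\[
\theta (\mc E) = \int_D \ch_2 (\mc E) \in H^2 (\Bun_G,k) .
\]
On the stack of modifications $\mc E \dashrightarrow \mc E'$ at $z$ bounded by $\Gr$, we have
$c = \theta (\mc E') - \theta (\mc E)$.
\end{lem}
\begin{proof}
Both sides vanish on the unit section, and by construction they agree on the fibre over the trivial bundle
$\mc E$. As $G$ is simply connected, $\Bun_G$ is connected \cite[Corollary IV.1.23]{FS}. Now apply
\eqref{eq:H2}.
\end{proof}

\begin{prop}\label{prop:Casimir}
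For any $q$ we have $T_y c - c T_y = [\Omega]$, where $\Omega \in \End (\mf s \otimes \mf s)$ is the action of
a nondegenerate $G^\vee$-invariant tensor $\sum_a u_a \otimes v_a \in \mf s \otimes \mf s$.
\end{prop}
\begin{proof}
Let $\mc S$ be the Satake sheaf of $\mf s \boxtimes \mf s$ on the local Hecke stack with legs $z$ and $y$. It
is a direct image from either of two convolution stacks, according to the order in which the modifications are
made. Cup product with the class $c$ of the modification at $z$ gives two maps
$c_1, c_2 : \mc S \to \mc S [2]$, which induce $T_y c$ and $c T_y$.

Over $y \neq z$ the two convolution stacks and their maps to $[L^+ G \backslash \Gr]$ coincide. So $c_1 - c_2$
lifts canonically to a map $\mc S \to i_* i^! \mc S [2]$. Since $\mc S$ is universally locally acyclic over $D$,
we have $i^! \mc S [2] \cong i^* \mc S$, see \cite[Proposition IV.2.19]{FS}. Therefore $c_1 - c_2 = [\Omega]$ for
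a canonical
\[
\Omega \in \End (i^* \mc S) = \End_{G^\vee}(\mf s \otimes \mf s) .
\]
The constructions of $c$ and $\Omega$ only involve a neighbourhood of $z$ in $D$. Replacing $F$ by a finite
separable extension replaces $D$ by a finite \'etale cover, which splits near $z$. So to compute $\Omega$ we may
assume that $G$ is split and that $q \equiv 1 \bmod \ell$. Then $H^2 (D,k)$ is one-dimensional, spanned by the
class $[z]$.

We apply the constant term functor \cite[\S VI.7 and VI.9]{FS}. That is, we take the initial bundle to be trivial,
restrict $\mc S$ to the semi-infinite orbit of a cocharacter $\nu$, and push forward to $D$ with compact supports.
Up to a shift, the result is the constant sheaf with fibre
\[
(\mf s \otimes \mf s)_\nu = \bigoplus\nolimits_{\lambda + \mu = \nu} \mf s_\lambda \otimes \mf s_\mu .
\]
On it $c_1$ and $c_2$ act by matrices with entries in $H^2 (D,k)$, whose difference is $\Omega \cdot [z]$.

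In either convolution Grassmannian, the preimage of the semi-infinite orbit is stratified by the pairs
$(\lambda,\mu)$. This gives a filtration of our constant sheaf which is preserved by $c_1$, respectively $c_2$. It
is split by the displayed decomposition, as one sees over $y \neq z$. So the diagonal blocks of $c_1$ and $c_2$ can be
computed on the strata. On the stratum $(\lambda,\mu)$ all bundles involved have a reduction to a Borel subgroup. Up to
a common sign, the associated torus bundles are $\mc O, \mc O (\lambda z), \mc O (\lambda z + \mu y)$ for $c_1$ and
$\mc O, \mc O (\mu y), \mc O (\lambda z + \mu y)$ for $c_2$.

Let $h_z, h_y \in H^2 (D \times D,k)$ be the first Chern classes of $\mc O (z)$ and $\mc O (y)$, restricted to $x$. By
the additivity of $\ch_2$, a bundle with torus bundle $\mc O (\lambda z + \mu y)$ has
\[
\theta = \frac{1}{2} \int_{x \in D} \sum\nolimits_\alpha
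\big( \langle \alpha,\lambda \rangle h_z + \langle \alpha,\mu \rangle h_y \big)^2 ,
\]
where $\alpha$ runs over the roots of $G$. By Lemma \ref{lem:theta}, the diagonal block of $c_1 - c_2$ at
$(\lambda,\mu)$ is the scalar
\[
- \sum\nolimits_\alpha \langle \alpha,\lambda \rangle \langle \alpha,\mu \rangle \int_{x \in D} h_z h_y .
\]
The class $h_y$ is supported on the diagonal, so it is a multiple of the class of the diagonal, and $h_z$ is its
restriction to $y = z$. The multiple is nonzero. Otherwise the local cycle class of $z$ would vanish, and $\mc O (1)$
would be an $\ell$-th power in $\mathrm{Pic}(X_C) = \Z$. Hence the last integral is a nonzero multiple of $[z]$.

The form $\sum_\alpha \langle \alpha,\lambda \rangle \langle \alpha,\mu \rangle$ is $W$-invariant, and it is
nondegenerate over $k$ because $\ell$ is large. It follows that there is a nondegenerate invariant tensor whose action
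$\Omega_0$ has the same diagonal blocks as $\Omega$. Regard $\Omega - \Omega_0$ as a $G^\vee$-equivariant map
$\End (\mf s)^* \to \End (\mf s)$. It vanishes on the zero weight space. As $G^\vee$ is adjoint and $\ell$ is large,
$\End (\mf s)$ is semisimple and all its irreducible constituents have the weight zero. Thus $\Omega = \Omega_0$.
\end{proof}

\subsection{Rigid sets of representations} \

We identify a representation $\tau$ of $G(F)$ with the sheaf $i_{1!} \tau$.

\begin{defn}
A set $\Sigma$ of irreducible $k$-representations of $G(F)$ is rigid if its members are projective and if, for all
$\tau \in \Sigma$ and all $V$, the complex $T_V \tau$ is a finite direct sum of shifts of members of $\Sigma$.
\end{defn}

For $\tau$ in a rigid set $\Sigma$ we have
\[
T_y \tau \cong \bigoplus\nolimits_{\tau' \in \Sigma} \tau' \boxtimes N_{\tau'}, \qquad
N_{\tau'} = R\Hom (\tau', T_y \tau) ,
\]
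where the $N_{\tau'}$ are bounded complexes of $\bW_F$-representations with finite dimensional cohomology. Let
$\Ad \, \phi_\tau$ be the representation of $\bW_F$ on $\mf s$ via $\phi_\tau$.

We will use the spectral action \cite[Chapter X]{FS}, which exists because $\ell$ is large. Perfect complexes on the
stack $Z^1 (\bW_F,G^\vee) / G^\vee$ act on the compact sheaves on $\Bun_G$. The vector bundle attached to $V$, with its
universal $\bW_F$-action, acts as $T_V$. Functions act on $\tau$ by their value at $\phi_\tau$.

\begin{lem}\label{lem:N}
Let $\Sigma$ be rigid and $\tau \in \Sigma$.
\enuma{
\item The $\bW_F$-representations $\bigoplus_{\tau'} H^* (N_{\tau'})$ and $\Ad \, \phi_\tau$ have the same set of
composition factors.
\item Suppose that $c : T_z \tau' \to T_z \tau' [2]$ is zero for all $\tau' \in \Sigma$. Let $N$ be a nonzero direct
summand of some $N_{\tau'}$ and let $H^n (N)$ be its highest nonzero cohomology group. Then $H^2 (\bW_F, H^n (N)) = 0$.
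}
\end{lem}
\begin{proof}
(a) An element $a \in k[\bW_F]$ is an endomorphism of the vector bundle attached to $\mf s$. By the Cayley--Hamilton
theorem, its characteristic polynomial on $\Ad \, \phi_\tau$ annihilates its action on $T_z \tau$. So if $a$ kills all
composition factors of $\Ad \, \phi_\tau$, then it is nilpotent on every $H^* (N_{\tau'})$. This gives one inclusion.

Conversely, suppose that $a$ kills every $H^* (N_{\tau'})$. Then it acts by zero on $T_z \tau$. The excursion operator
$\tau \to T_{\mf s^*} T_{\mf s} \tau \xrightarrow{a} T_{\mf s^*} T_{\mf s} \tau \to \tau$ is the trace of $a$ on
$\Ad \, \phi_\tau$, so this trace vanishes. The multiplicities in $\Ad \, \phi_\tau$ are smaller than $\ell$, and the other
inclusion follows.

(b) The assumption implies that $T_y c$ and $c T_y$ vanish at $\tau$. By Proposition \ref{prop:Casimir}, $[\Omega] = 0$ on
$T_z T_y \tau$. Apply the Hecke operator of $\mf s^* \boxtimes \mf s^*$ with legs $z$ and $y$, and compose on both sides with
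the maps induced by
\[
\mf s \boxtimes k \xrightarrow{\ad \boxtimes \mathrm{unit}} \End (\mf s) \boxtimes \End (\mf s), \qquad
\End (\mf s) \boxtimes \End (\mf s) \xrightarrow{\mathrm{tr} \boxtimes \mathrm{pr}} k \boxtimes \mf s .
\]
Here pr is the orthogonal projection onto $\ad (\mf s)$. We find that $[\Omega'] : T_z \tau \boxtimes k \to T_y \tau [2]$
vanishes, where
\[
\Omega' (w) = \sum\nolimits_a \mathrm{tr} (\ad \, w \, \ad \, u_a) \, v_a \qquad (w \in \mf s) .
\]
Since $\Omega'$ is an automorphism of $\mf s$, the Gysin map $i^* N \to R\Gamma (D,N)[2]$ is zero. In degree $n$ it is a map
$H^n (N) \to H^2 (\bW_F, H^n (N))$. This map is surjective, because it is dual to the inclusion of the invariants in
$H^n (N)^* (1)$.
\end{proof}

\begin{thm}\label{thm:rigid}
Let $\tau$ belong to a rigid set $\Sigma$.
\enuma{
\item If $q \equiv 1 \bmod \ell$, then the trivial representation is not a composition factor of $\Ad \, \phi_\tau$.
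\item Suppose that the image of $\phi_\tau$ in $\Aut (G^\vee)$ and its centralizer $S \subset G^\vee$ are finite of order
prime to $\ell$. Then $k(1)$ is not a composition factor of $\Ad \, \phi_\tau$.
}
\end{thm}
\begin{proof}
(a) The class $\theta$ acts on $\tau' \in \Sigma$ by an element of $\Ext^2 (\tau',\tau') = 0$. So it also acts by zero on
$T_z \tau'$, and Lemma \ref{lem:theta} shows that Lemma \ref{lem:N}.b applies.

Here $k(1) = k$. By Tate duality and the vanishing of Euler characteristics, nontrivial irreducible representations of $\bW_F$
have no cohomology. Hence $N_{\tau'} = N \oplus N'$, where all composition factors of $H^* (N)$ are trivial and none of those of
$H^* (N')$ is. If $N \neq 0$, then its highest cohomology group has the quotient $k(1)$, so it has a nonzero $H^2$. Thus $N = 0$,
and we conclude with Lemma \ref{lem:N}.a.

(b) The centralizer scheme of $\phi_\tau$ is smooth and $\Ad \, \phi_\tau$ is semisimple. As $S$ is finite, $\Ad \, \phi_\tau$ has
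no trivial composition factor.

First we show that the degrees in which $T_V \tau$ lives are bounded independently of $V$. Consider the component of
$Z^1 (\bW_F,G^\vee)_k$ that contains $\phi_\tau$. Let $\mc K$ be the Koszul algebra on generators of the maximal ideal of
$\phi_\tau$ in the ring of invariant functions. Its support consists of the orbits that have $\phi_\tau$ in their closure. As $S$ is
finite, there is only one such orbit. So $[\mathrm{Spec}\, \mc K / G^\vee]$ is a nilpotent derived thickening of $BS$, and coherent
sheaves on it have no higher cohomology. Therefore a split injection between vector bundles lifts from $BS$.

Choose a representation $V_0$ of $G^\vee$ that contains all irreducible representations of $S$. Then every $V \otimes \mc K$ is a direct
summand of a sum of copies of $V_0 \otimes \mc K$. The complex $\mc K * \tau$ is an iterated extension of shifts of $\tau$, with
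$H^0 = \tau$. Since $\tau$ is projective, it is a direct summand. Hence $T_V \tau$ is a direct summand of a sum of copies of
$T_{V_0}(\mc K * \tau)$, which gives the bound.

For $\tau_1, \tau_2 \in \Sigma$, let $\Delta (\tau_1,\tau_2)$ be the set of $n \in \Z$ such that $\tau_2 [n]$ is a direct summand of
$T_V \tau_1$ for some $V$. Composition and adjunction give
\[
\Delta (\tau_1,\tau_2) + \Delta (\tau_2,\tau_3) \subset \Delta (\tau_1,\tau_3), \qquad
\Delta (\tau_2,\tau_1) = - \Delta (\tau_1,\tau_2) .
\]
We may replace $\Sigma$ by the rigid subset of those $\tau'$ for which $\Delta (\tau,\tau')$ is nonempty. The group $\Delta (\tau,\tau)$ is
bounded, hence zero. Thus every $\Delta (\tau_1,\tau_2)$ has exactly one element. It follows that $\Hom (T_z \tau', T_z \tau' [2]) = 0$ for
all $\tau' \in \Sigma$, and that each $N_{\tau'}$ is a shift of a single representation $N$. By Lemma \ref{lem:N}, $N$ has no trivial
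composition factor and $H^2 (\bW_F,N) = 0$.

The group $H^2 (\bW_F,N)$ is the space of Frobenius coinvariants of $H^1 (\bI_F,N)$. Let $L$ be irreducible. Frobenius has the eigenvalue $1$ on
$H^0 (\bI_F,L)$ only if $L = k$, and it has the eigenvalue $1$ on $H^1 (\bI_F,k(1))$. So the generalized $1$-eigenspace of $H^1 (\bI_F,-)$ is an
exact functor on the subquotients of $N$, which vanishes on $N$ but not on $k(1)$. Hence $k(1)$ does not occur in any $N_{\tau'}$, and by Lemma
\ref{lem:N}.a it does not occur in $\Ad \, \phi_\tau$.
\end{proof}

\section{The depth of essentially tame Langlands parameters}

Now $G$ is again any tamely ramified reductive group. Let $G_\ssc$ be the simply connected cover of $G_\der$. Its dual group is the adjoint group
$G^\vee_\ad$ of $G^\vee$, and we put $\mf s = \Lie (G^\vee_\ad)$. Following \cite{GrRe}, we call a complex parameter $\phi$ \emph{inertially
discrete} if $\mf s^{\phi (\bI_F)} = 0$.

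\subsection{Blocks of defect zero} \

\begin{defn}\label{def:isolated}
Let $\ell$ be large. A pair $(r,\psi) \in \mc D (G)$ is $\ell$-isolated if it is not the image of an element of $\mc D (H)$ for any of the
following groups $H$:
\begin{itemize}
\item a proper Levi subgroup of $G$;
\item a group $G_b$ with $b$ not basic;
\item the centralizer of a noncentral element of $G(F)$ of order $\ell$.
\end{itemize}
\end{defn}

\begin{prop}\label{prop:isolated}
Let $(r,\psi)$ be $\ell$-isolated and put $\epsilon = e_r e_\psi$.
\enuma{
\item There is a rigid set $\Sigma$ of representations of $G_\ssc (F)$ such that every $k$-representation of $G(F)$ on which $\epsilon = 1$
restricts to a direct sum of members of $\Sigma$.
\item If $\pi$ is an irreducible $\overline\Q_\ell$-representation on which $\epsilon = 1$, then the traces of $\phi_\pi (\bW_F)$ on $\mf s$ lie in
the maximal unramified extension $\Q_\ell^{\rm ur}$ of $\Q_\ell$.
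}
\end{prop}
\begin{proof}
Let $\mc O$ be the ring of integers of $\Q_\ell^{\rm ur}$. Let $G^+ \subset G(F)$ be the preimage of $(G / G_\der)(F)_{0+}$. This is an open normal
subgroup which contains all the groups $G(F)_{x,0+}$. It meets the centre of $G$ in a compact group without elements of order $\ell$. Twisting by a
$\overline\Q_\ell$-valued character of $G(F)/G^+$ changes neither depths nor wild types. Hence $\epsilon$ is supported on $G^+$, and we can regard it
as an element of the Bernstein centre of $G^+$.

Let $\mc C$ be the category of $k$-representations of $G^+$ on which $\epsilon = 1$. Its irreducible objects have depth $r$, so they all have nonzero
fixed vectors under one open pro-$p$ subgroup $K_0$. Thus $\mc C$ is the category of modules over $A \otimes k$, where
\[
A = \epsilon \, C_c (K_0 \backslash G^+ / K_0, \mc O) .
\]
By the first condition of Definition \ref{def:isolated} and Theorems \ref{thm:FS}.c and \ref{thm:MP}, all objects of $\mc C$ are cuspidal. Finitely
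generated cuspidal representations of $G^+$ are admissible \cite[\S II.2.7]{Vig}, so $A$ is free of finite rank over $\mc O$. The double cosets of $K_0$
have volumes that are powers of $p$. Hence $f \mapsto f(1)$ is a nondegenerate trace on $A \otimes k$, and this algebra is self-injective.

We claim that every $\rho \in \mc C$ is projective over every compact open subgroup $K_1 \subset G^+$. Let $Q$ be a Sylow $\ell$-subgroup of $K_1$; it is
finite. Let $K \subset K_1$ be an open normal pro-$p$ subgroup, with idempotent $e_K$, and put $f = \epsilon * e_K$. Let $s \in Q$ have order $\ell$. By
the third condition of Definition \ref{def:isolated}, Corollary \ref{cor:Br}.b and \eqref{eq:Br}, $f$ vanishes on the centralizer of $s$. As $K$ is pro-$p$,
every double coset of $K$ which is normalized by $s$ meets that centralizer. So $Q$ acts freely, by conjugation, on the double cosets in the support of $f$.
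Therefore
\[
f = \sum\nolimits_{s \in Q} s f_0 s^{-1} \quad \text{for some } f_0 \in C_c (K \backslash G^+ / K, k) .
\]
Since $f$ acts on $\rho^K$ as the identity, Higman's criterion shows that $\rho^K$ is projective over $Q$, and hence over $K_1 / K$. The claim follows as $K$
shrinks.

Tensoring $\rho$ with the chain complex of the barycentric subdivision of the reduced building now gives a finite projective resolution of $\rho$. Over a finite
dimensional self-injective algebra, modules of finite projective dimension are projective. Hence $A \otimes k$ is semisimple, and $A$ is a product of matrix
algebras over $\mc O$.

We deduce (b). Every irreducible $\overline\Q_\ell$-representation of $G^+$ on which $\epsilon = 1$ is invariant under
$\Gal (\overline\Q_\ell / \Q_\ell^{\rm ur})$. So $\pi$ and any of its conjugates under this group have a common constituent on $G_\ssc (F)$. By Theorem
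\ref{thm:FS}.c their parameters have the same traces on $\mf s$, and (b) follows from Theorem \ref{thm:FS}.a.

For (a), let $\rho \in \mc C$ be irreducible. It is a direct summand of $C_c (G^+ / K_0,k)$. The stabilizers in $G_\ssc (F)$ of points of $G^+ / K_0$ are compact
open of pro-order prime to $\ell$, so $\rho$ is projective over $G_\ssc (F)$. Being cuspidal, it contains an irreducible representation of $G_\ssc (F)$. The sum of
all such subrepresentations is $G^+$-stable, so the restriction of $\rho$ is semisimple. Let $\Sigma$ be the set of irreducible constituents obtained in this way.

Every $\tau \in \Sigma$ is a direct summand of the restriction of an irreducible representation $\pi$ of $G(F)$ on which $\epsilon = 1$. Let $V$ be a representation
of $G^\vee_\ad$. Then $T_V i_{1!} \pi$ is supported on the neutral component of $\Bun_G$, whose only basic point is $b = 1$. By Theorems \ref{thm:Hecke} and
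\ref{thm:FS}.d, all irreducible subquotients of its stalks have depth $r$ and a wild type that maps to $\psi$. By the second condition of Definition
\ref{def:isolated}, the stalks at $b \neq 1$ vanish.

Pullback along $\Bun_{G_\ssc} \to \Bun_G$ commutes with $T_V$ \cite[proof of Theorem IX.6.1]{FS}, and the preimage of the stratum $b = 1$ is the stratum $b = 1$. So
$T_V \tau$ is supported on that stratum, and its cohomology groups are direct sums of members of $\Sigma$. These are projective and $T_V \tau$ is compact. Hence it is a
finite direct sum of shifts of members of $\Sigma$.
\end{proof}

\subsection{Reduction to inertially discrete parameters} \

We will use twice the following result of Borel and Mostow \cite{BoMo}:
\begin{equation}\label{eq:BM}
\parbox{0.8\textwidth}{an automorphism of finite order of a nonzero complex semisimple Lie algebra has a nonzero fixed vector.}
\end{equation}

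\begin{thm}\label{thm:reduction}
Let $\pi$ be an irreducible representation of $G(F)$. There exist a finite unramified extension $F_1 / F$, a tamely ramified reductive $F_1$-group $H$ whose dual group is
a Levi subgroup of $G^\vee$, and an irreducible complex representation $\pi'$ of $H(F_1)$, such that:
\begin{itemize}
\item $d(\pi') = d(\pi)$;
\item the wild type of $\phi_{\pi'}$ maps to that of $\phi_\pi$, so $d(\phi_{\pi'}) = d(\phi_\pi)$;
\item $\phi_{\pi'}$ is inertially discrete.
\end{itemize}
\end{thm}
\begin{proof}
We use induction on the absolute semisimple rank. For tori there is nothing to prove. Let $(r,\psi) \in \mc D (G)$ be the pair attached to $\pi$. Let $h$ be the order of the
automorphism group of the absolute root system.

Choose a large prime $n \neq p$ with $n > 6$. By Zsigmondy's theorem there is, for every divisor $d$ of $h$, a prime $\ell_d$ modulo which $q$ has order $nd$. Then $\ell_d > n$,
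so $\ell_d$ is large. By Corollary \ref{cor:Br}.a we may replace $F$ by its unramified extension of degree $n$. After that, $q$ has order $d$ modulo $\ell_d$.

If $(r,\psi)$ fails to be $\ell_d$-isolated for some $d$, then it comes from a group of smaller semisimple rank, and we are done by induction. So we assume that it is
$\ell_d$-isolated for all $d$. Let $\pi'$ be an irreducible complex representation of $G(F)$ with pair $(r,\psi)$. We will show that its parameter is inertially discrete.

The representation $\pi'$ is supercuspidal. After an unramified twist its central character has finite order, and then it can be reduced modulo every $\ell \neq p$
\cite[\S II.4.12]{Vig}. Let $\phi : \bW_F \to \Aut (G^\vee_\ad)$ be induced by $\phi_{\pi'}$, and let $S \subset G^\vee_\ad$ be its centralizer. By Theorem \ref{thm:FS} and
Proposition \ref{prop:isolated}.a, the semisimplified reduction of $\phi$ modulo $\ell_d$ is the parameter of a member of a rigid set.

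First we take $d = 1$. Theorem \ref{thm:rigid}.a implies that $\mf s^{\phi (\bW_F)} = 0$, so $S$ is finite. Some power of $\phi (\Frob)$ lies in $S$, so $\phi (\bW_F)$ is finite as
well. The space $\mf a = \mf s^{\phi (\bI_F)}$ is the Lie algebra of a reductive group, and $\phi (\Frob)$ acts on it without nonzero fixed vectors. By \eqref{eq:BM} it is the Lie
algebra of a torus. An automorphism of $G^\vee_\ad$ which stabilizes a torus acts on it like an automorphism of the root system of a maximal torus containing it. So $\phi (\Frob)$ acts
on $\mf a$ with order dividing $h$, and its characteristic polynomial has integer coefficients.

Suppose that $\mf a \neq 0$. Then for some divisor $d$ of $h$, all primitive $d$-th roots of unity are eigenvalues of $\phi (\Frob)$ on $\mf a$. We put $\ell = \ell_d$ and check the
hypotheses of Theorem \ref{thm:rigid}.b.

The group $\phi (\bW_F)$ has no element of order $\ell$. Indeed, by Proposition \ref{prop:isolated}.b its characteristic polynomial on $\mf s$ would be divisible by the $\ell$-th cyclotomic
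polynomial, whereas $\ell - 1 > \dim \mf s$. Neither does $S$ contain an element $s$ of order $\ell$. For the centralizer of $s$ would be a proper Levi subgroup, whose centre is a torus
containing $s$. On this torus $\phi (\bW_F)$ would act through a group of order dividing $h$. Since it fixes $s$ and $\ell \nmid h$, it would fix a nontrivial subtorus, but $S$ is finite.

We may assume that $\phi$ takes values in the $\overline\Z_\ell$-points of $\Aut (G^\vee_\ad)$. Its image has order prime to $\ell$, so its reduction $\overline\phi$ is semisimple and its
centralizer is a smooth group scheme over $\overline\Z_\ell$, of relative dimension zero. By Hensel's lemma the centralizer of $\overline\phi$ embeds in $S$. Now Theorem \ref{thm:rigid}.b says
that $k(1)$ does not occur in $\Ad \, \overline\phi$. On the other hand, $q$ is a primitive $d$-th root of unity in $k$, so $k(1)$ occurs in the reduction of $\mf a$. This contradiction shows
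that $\mf a = 0$.
\end{proof}

\subsection{Depth preservation} \

\begin{thm}\label{thm:main}
Let $G$ be a connected reductive group which splits over a tamely ramified extension of $F$, and let $\pi$ be an irreducible representation of $G(F)$. Suppose that $\phi_\pi$ is essentially tame
and satisfies \eqref{eq:R}. Then $d(\pi) = d(\phi_\pi)$.
\end{thm}
\begin{proof}
Put $m = m(\phi_\pi)$. Let $E$ be obtained from $F$ by adjoining first $\mu_l$ for all primes $l$ dividing $m$, and then an $m$-th root of $\varpi$. By \eqref{eq:R}, $E/F$ is a tower of cyclic
extensions of prime degrees different from $p$. We have $\bP_E = \bP_F$ and $\bI_E^{mr} = \bI_F^r$ for $r > 0$. So in view of Corollary \ref{cor:Br}.a we may replace $F$ by $E$; this multiplies both
depths by $m$. Then $\bI_F$ acts trivially on the quotient $\phi_\pi (\bP_F)$ of $\bP_F$.

Let $H$ and $\pi'$ be as in Theorem \ref{thm:reduction}, and put $A = \phi_{\pi'}(\bP_F) \subset H^\vee$. This $p$-group is centralized by $\phi_{\pi'}(\bI_F)$. It lies in a torus of $G^\vee$, so it lies
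in every maximal torus of $Z_{G^\vee}(A)^\circ$. One of these contains $Z(H^\vee)^\circ$ and is therefore a maximal torus of $H^\vee$. Thus $Z = Z_{H^\vee}(A)^\circ$ is a reductive subgroup of maximal rank
in $H^\vee$, and $A \subset Z$.

The inertia group acts on $Z$ through a cyclic group of some order $n$ prime to $p$. Since $\phi_{\pi'}$ is inertially discrete, \eqref{eq:BM} shows that $Z$ is a torus. Its image $Z_\ad$ in $H^\vee_\ad$ has only
finitely many $\bI_F$-fixed points. The norm map sends the connected group $Z_\ad$ to this finite group, so it is trivial. On the fixed points it is the $n$-th power map, so they have order prime to $p$. Hence
$A$ is central in $H^\vee$, and $H^\vee = Z$ is a torus.

For tamely ramified tori the correspondence preserves depths \cite[\S 7.10]{Yu}. We conclude that
\[
d(\pi) = d(\pi') = d(\phi_{\pi'}) = d(\phi_\pi) . \qedhere
\]
\end{proof}

Condition \eqref{eq:R} was needed only because Corollary \ref{cor:Br}.a does not cover unramified extensions of degree $p$. Essential tameness cannot be dropped, as the example for $\SL_2 (\Q_2)$ in
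\cite[\S 3.3]{ABPS} shows. For tame parameters both hypotheses hold automatically.

\begin{cor}\label{cor:zero}
Let $G$ be a connected reductive group which splits over a tamely ramified extension of $F$. An irreducible representation $\pi$ of $G(F)$ has depth zero if and only if $\phi_\pi$ is trivial on $\bP_F$.
\end{cor}
\begin{proof}
If $\phi_\pi$ is trivial on $\bP_F$, then $m(\phi_\pi) = 1$ and Theorem \ref{thm:main} gives $d(\pi) = 0$.

Conversely, suppose that $d(\pi) = 0$. For quasi-split $G$ the result is proved in \cite{DaLa}, on the basis of \cite{Sch}. Assume next that the centre of $G$ is a torus. Then the same holds for all $G_b$, and $G_{b_0}$ is
quasi-split for some basic $b_0$. Choose a Weyl module $V$ such that $T_V$ moves the neutral component of $\Bun_G$ to the component of $b_0$. By Lemma \ref{lem:coeff} we may work over $k$, with $\ell \nmid \dim V$. Then
$i_{1!} \pi$ is a direct summand of $T_{V^*} T_V i_{1!} \pi$, so some stalk $i_b^* T_V i_{1!} \pi$ is nonzero. By Theorems \ref{thm:Hecke} and \ref{thm:FS}.d, the wild type of $\pi$ comes from a depth zero representation of
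$G_b (F)$. Either $b = b_0$, or $G_b$ has smaller semisimple rank than $G$. So this wild type is trivial, by induction.

In general, choose a tamely ramified maximal torus $T \subset G$ and put $\widetilde G = (G \times T) / Z(G)$. The smooth induction of $\pi$ to $\widetilde G (F)$ has nonzero vectors fixed by some $\widetilde G (F)_{x,0+}$, so it has an
irreducible subquotient $\widetilde\pi$ of depth zero. Let $\psi$ be the wild type of $\phi_\pi$. By Theorem \ref{thm:FS}.c, $e_\psi$ acts by $1$ on all $\widetilde G (F)$-conjugates of $\pi$. Hence it acts by $1$ on the induced
representation and on $\widetilde\pi$. So $\psi$ is the image of the wild type of $\phi_{\widetilde\pi}$, which is trivial because the centre of $\widetilde G$ is a torus.
\end{proof}

Applied to all the groups $G_b$, this describes the direct summand of the category of $k$-sheaves on $\Bun_G$ that is cut out by the tame parameters. In every residual characteristic, it consists of the complexes all of whose stalks have depth zero.

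\end{document}
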